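\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\HH{\mathcal{H}}
\newcommand\eps{\varepsilon}
\newcommand\cx{\operatorname{cx}}
\newcommand\Supp{\operatorname{Supp}}

\begin{document}

\title[The strong Littlewood conjecture]{The strong Littlewood conjecture up to an additive constant, and an inverse theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

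\begin{abstract}
Let $A$ be a set of $N$ integers, and write $\Vert 1_A\Vert_A$ for the $L^1$-norm of the exponential sum $\sum_{a\in A}e^{2\pi i a\theta}$. The strong Littlewood conjecture asserts that this norm is least when $A$ is an arithmetic progression, in which case it is $\frac{4}{\pi^2}\log N+O(1)$. We prove that
\[ \Vert 1_A\Vert_A\geq \frac{4}{\pi^2}\log N-C\]
for every $A$, where $C$ is an absolute constant.

We also solve the inverse Littlewood problem. If $\Vert 1_A\Vert_A\leq K\log N$ and $\eta>0$, then outside a set of at most $N^{\eta}$ points $1_A$ is a signed sum of $O_{K,\eta}(1)$ indicator functions of arithmetic progressions.
\end{abstract}

\maketitle

\section{Introduction}

For a finitely supported function $f$ on $\Z$ put $\widehat f(\theta):=\sum_x f(x)e(x\theta)$, where $e(\theta):=e^{2\pi i\theta}$. The \emph{algebra norm} of $f$ is $\Vert f\Vert_A:=\int_0^1|\widehat f(\theta)|\,d\theta$. The basic fact about the algebra norm of a set is the following.

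\begin{theorem}[Littlewood's conjecture]\label{littlewood}
There is an absolute constant $c>0$ such that $\Vert 1_A\Vert_A\geq c\log N$ for every set $A$ of $N$ integers.
\end{theorem}

The problem goes back to Hardy and Littlewood \cite{hl}, and was solved independently by Konyagin \cite{konyagin} and by McGehee, Pigno and Smith \cite{mps}. Their work left two questions open.

The first concerns the constant. An arithmetic progression of length $N$ has norm $\frac4{\pi^2}\log N+O(1)$, and the \emph{strong Littlewood conjecture} states that no set of the same size has smaller norm. Stegeman \cite{stegeman} and Yabuta \cite{yabuta} obtained Theorem \ref{littlewood} with $c\approx0.129$. The best asymptotic value known to us, roughly $0.17$, is due to Bloom and Green \cite{bloom-green}. We obtain the conjectured value $4/\pi^2=0.405\ldots$, with a bounded error.

\begin{theorem}[Sharp Littlewood inequality]\label{sharp}
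There is an absolute constant $C$ such that every set $A$ of $N\geq1$ integers satisfies
\[ \Vert 1_A\Vert_A\geq\frac4{\pi^2}\log N-C.\]
\end{theorem}

\begin{remark}
Thus progressions are extremal to within an additive constant. We do not prove that they are exactly extremal.
\end{remark}

The second question is the \emph{inverse Littlewood problem}, posed by Green \cite{green-icm}: if $\Vert 1_A\Vert_A\leq K\log N$, must $A$ be close to a combination of boundedly many progressions? It is known that such sets have small additive dimension; see Konyagin and Shkredov \cite{ks}, and Bedert \cite{bedert} for an application of such information to sum-free sets. The closest earlier work is again \cite{bloom-green}. There it is shown that $A$ has a subset of size $N^{0.99}$ with doubling $K^{O(1)}$, and hence contains a $k$-term progression once $N$ is large in terms of $k$ and $K$. We answer the question affirmatively, with a power saving.

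\begin{theorem}[Inverse Littlewood theorem]\label{inverse}
Let $K\geq1$ and $0<\eta\leq1$. Suppose that $A$ is a set of $N\geq2$ integers with $\Vert 1_A\Vert_A\leq K\log N$. Then
\[ 1_A=\sum_{j=1}^L\pm1_{P_j}+h,\]
where the $P_j$ are arithmetic progressions, $\sum_x|h(x)|\leq N^\eta$, and $L$ is bounded in terms of $K$ and $\eta$ alone.
\end{theorem}

\begin{corollary}\label{cor}
Let $A$ be as in Theorem \ref{inverse}.
\begin{enumerate}
\item For every $\eps>0$ there is a union of $O_{K,\eps}(1)$ arithmetic progressions which differs from $A$ in at most $\eps N$ points.
\item $A$ contains an arithmetic progression of length at least $cN^c$, where $c>0$ depends only on $K$.
\end{enumerate}
\end{corollary}

Both theorems come from a statement about a single level of the Fourier transform.

\begin{definition}[Tame functions]
Let $K,\lambda\geq1$. A finitely supported function $f:\Z\to\Z$ is \emph{$(K,\lambda)$-tame} if $\Vert f\Vert_\infty\leq K$ and
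\[ \int_{\lambda/R\leq|\widehat f|\leq\lambda R}|\widehat f(\theta)|\,d\theta\leq K\log R\qquad\text{for all }R\geq2.\]
\end{definition}

\begin{theorem}[Main theorem, one-level version]\label{main}
For every $K\geq1$ there is a number $L(K)$ with the following property. If $\lambda\geq L(K)$ and $f$ is $(K,\lambda)$-tame, then $f=\sum_{j=1}^L\pm1_{P_j}+h$, where the $P_j$ are arithmetic progressions, $L\leq L(K)$ and $\sum_x|h(x)|\leq L(K)\lambda$.
\end{theorem}

The proof follows the strategy of the quantitative idempotent theorem of Green and Sanders \cite{green-sanders}. They show that an integer-valued function of bounded algebra norm concentrates on an approximate group. Averaging over a refinement of that approximate group splits the function into parts which are still almost integer-valued. Finally, an integer-valued part which is almost invariant under translation is truly invariant, and so is made of cosets.

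Our functions have unbounded norm, so we run this argument on the part of $\widehat f$ of size about $\lambda$. The new point is that, for integer-valued functions on $\Z$, almost-invariance of that part forces almost-invariance of the whole function, with an error $O(\lambda)$ however large its support may be. Here we use outer functions to exploit the ordering of $\Z$, a device familiar from \cite{fournier} and \cite{mps}. The induction on the norm in \cite{green-sanders} is replaced by an induction along $\Z$, from left to right.

Theorem \ref{inverse} is deduced from Theorem \ref{main} in Section \ref{sec-main}. Theorem \ref{sharp} and Corollary \ref{cor} are deduced in Section \ref{sec-sums}, which is independent of Sections \ref{sec-filters}--\ref{sec-step}.

\section{Notation and conventions}

We refer to \cite{tao-vu} for background in additive combinatorics.

\textsc{fourier analysis.} We use counting measure on $\Z$ and Lebesgue measure on $\T=\R/\Z$, and write $\Vert\theta\Vert_\T$ for the distance from $\theta$ to the nearest integer. The definitions of $\widehat u$ and $\Vert u\Vert_A$ extend to $u\in\ell^2(\Z)$. We put
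\[ \tau_au(x):=u(x-a),\qquad \Delta_a:=I-\tau_a,\qquad Q_tu:=u1_{(-\infty,t]}.\]
We often use the fact that $\Vert v\Vert_1\leq\Vert v\Vert_2^2$ when $v$ is integer-valued. Throughout, $\kappa:=4/\pi^2$.

\textsc{progressions and complexity.} A \emph{progression} is a set $\{x,x+q,\dots,x+(l-1)q\}$ with $q,l\geq1$, and $q$ is its \emph{difference}. Given $\lambda$, the \emph{complexity} $\cx(g)$ of a finitely supported $g:\Z\to\Z$ is the least integer $L\geq0$ such that $g$ is a sum of at most $L$ functions $\pm1_P$, with $P$ a progression, and a function $h$ with $\Vert h\Vert_1\leq L\lambda$. Clearly $\cx(g+g')\leq\cx(g)+\cx(g')$.

\textsc{limits.} Several proofs examine a sequence of counterexamples, indexed by $n$. We fix a non-principal ultrafilter on the positive integers, and a statement about sequences is said to hold if it holds for \emph{most} $n$, meaning for a set of $n$ in the ultrafilter. The index $n$ is suppressed. The symbols $O(\cdot)$, $\ll$, $o(\cdot)$ and all limits refer to the ultrafilter. Implied constants may depend on the sequences in question, but not on $n$. A bounded sequence of integers may therefore be treated as a constant. If $X$ is a sequence of sets then $a\in X$ means that $a_n\in X_n$.

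\textsc{a hilbert space.} Given a sequence $\lambda\to\infty$, let $\HH$ be the space of sequences $u$ in $\ell^2(\Z)$ with $\Vert u\Vert_2^2=O(\lambda)$, modulo those with $\Vert u\Vert_2^2=o(\lambda)$. With the inner product
\[ \langle u,v\rangle_\HH:=\lim\lambda^{-1}\sum_xu(x)\overline{v(x)}\]
this is an ultraproduct of Hilbert spaces, and so is a Hilbert space. Every uniformly bounded sequence of operators on $\ell^2(\Z)$ acts on $\HH$.

We call a sequence $u$ \emph{flat} if $\Vert u\Vert_2^2=O(\lambda)$ and $\Vert\widehat u\Vert_\infty=O(\lambda)$. We call it \emph{admissible} if it is flat and, for each $\delta>0$, there is $u'$ with $\Vert u'\Vert_A=O(1)$ and $\Vert u-u'\Vert_\HH\leq\delta$. Both properties are preserved by sums and by uniformly bounded Fourier multipliers.

\section{The main argument}\label{sec-main}

Theorem \ref{main} rests on the following lemma, which is proved in the next five sections. It says that an initial segment of $f$ whose complexity is bounded at all has complexity bounded by a constant fixed in advance.

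\begin{lemma}[Inductive step]\label{step}
Fix $K$. Suppose that $\lambda\to\infty$ and that $f$ is a sequence of $(K,\lambda)$-tame functions. Then there is an integer $L_*$ such that every sequence of integers $t$ with $\cx(Q_tf)=O(1)$ satisfies $\cx(Q_tf)\leq L_*$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} assuming Lemma \ref{step}]
If the theorem is false for some $K$ then there are $\lambda_n\geq n$ and $(K,\lambda_n)$-tame functions $f_n$ of complexity greater than $n$. Let $L_*$ be given by the lemma, and suppose that $n>\max(K,L_*)$. As $t$ runs through $\Z$, the quantity $\cx(Q_tf_n)$ starts at $0$ and ends above $L_*$. It increases by at most $1$ at each step, since $\Vert f_n\Vert_\infty\leq\lambda_n$. Hence it equals $L_*+1$ at some point $t_n$, contrary to the lemma.
\end{proof}

To apply the theorem we must find a level at which $1_A$ is tame. Define a measure $\mu$ on $[0,\infty)$ by
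\[ \mu(I):=\int_{\{\theta\,:\,\log|\widehat{1}_A(\theta)|\in I\}}|\widehat{1}_A(\theta)|\,d\theta,\]
so that $\mu(\R)\leq\Vert1_A\Vert_A$. The set where $|\widehat1_A|<1$ contributes at most $1$ to the norm. Therefore
\begin{equation}\label{tame-crit}
\mu([y-s,y+s])\leq Ks\text{ for all }s>0\quad\Longrightarrow\quad1_A\text{ is }(K+2,e^y)\text{-tame}.
\end{equation}
We also recall a consequence of the Hardy--Littlewood maximal inequality. If $\nu$ is a finite measure on $\R$ and $I$ is an interval, then some $y\in I$ satisfies
\begin{equation}\label{maximal}
\nu([y-s,y+s])\leq8s\,\nu(\R)/|I|\qquad\text{for all }s>0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{inverse}]
Apply \eqref{maximal} with $\nu=\mu$ and $I=[\frac\eta4\log N,\frac\eta2\log N]$. By \eqref{tame-crit}, $1_A$ is $(32K/\eta+2,\lambda)$-tame for some $\lambda\in[N^{\eta/4},N^{\eta/2}]$. If $N$ is large in terms of $K$ and $\eta$, the result follows from Theorem \ref{main}. Otherwise we write $A$ as a union of $N$ progressions of length one.
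\end{proof}

\section{Filters}\label{sec-filters}

\begin{definition}[Filters]
A \emph{filter} is a function $\Phi\in L^\infty(\T)$ with $|\Phi|\leq1$ whose Fourier series involves only the characters $e(k\theta)$ with $k\geq0$. It acts on $\ell^2(\Z)$ by $(\Phi u)^\wedge:=\Phi\widehat u$. We write $\eps(\Phi):=\Vert1-\Phi\Vert_{L^2(\T)}$.
\end{definition}

Filters are contractions which commute with one another and with translations. A product of filters is a filter, and $\eps(\Phi\Psi)\leq\eps(\Phi)+\eps(\Psi)$. A filter is convolution with a function supported on $[0,\infty)$, so
\begin{equation}\label{causal}
Q_t\Phi=Q_t\Phi Q_t.
\end{equation}
By Parseval's identity we also have
\begin{equation}\label{near-id}
\Vert v-\Phi v\Vert_2\leq\Vert v\Vert_1\,\eps(\Phi).
\end{equation}
The following lemma shows that a filter cannot hide a large integer-valued function.

\begin{lemma}[Rigidity]\label{rigid}
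Let $v:\Z\to\Z$ be finitely supported, let $\Phi$ be a filter, and let $t\in\Z$ and $\beta>0$. Suppose that
\[ \Vert Q_t\Phi v\Vert_2\leq\beta,\qquad\Vert v\Vert_\infty\leq\beta,\qquad\beta\eps(\Phi)\leq\tfrac15.\]
Then $\Vert Q_tv\Vert_2\leq2\beta$.
\end{lemma}

\begin{proof}
If not, let $s\leq t$ be least such that $w:=Q_sv$ has $\Vert w\Vert_2>2\beta$. Then $\Vert w\Vert_1\leq\Vert w\Vert_2^2\leq5\beta^2$. By \eqref{causal} we have $w=Q_s\Phi v+Q_s(w-\Phi w)$, and so \eqref{near-id} gives $\Vert w\Vert_2\leq\beta+5\beta^2\eps(\Phi)\leq2\beta$. This is a contradiction.
\end{proof}

We need two families of filters. From here until the end of Section \ref{sec-step}, apart from in Section \ref{sec-periods}, $\lambda$ is a sequence tending to infinity.

\begin{lemma}[Filtering a tame function]\label{filter-f}
Let $f$ be a sequence of $(K,\lambda)$-tame functions. For each fixed integer $k\geq0$ there is a sequence of filters $\Phi_k$ such that $\Phi_kf$ is admissible and $\lambda\eps(\Phi_k)^2\leq CK(k+1)2^{-k}$, where $C$ is absolute.
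\end{lemma}

\begin{proof}
For $j\in\Z$ let $E_j:=\{\theta:2^j\lambda<|\widehat f(\theta)|\leq2^{j+1}\lambda\}$. Tameness gives
\[ \int_{E_j}|\widehat f|\leq K(|j|+1),\qquad|E_j|\leq K(|j|+1)2^{-j}/\lambda.\]
Put $\phi:=\log^+(|\widehat f|/2^k\lambda)$, and let $\Phi_k:=\exp(-\phi-i\widetilde\phi)$, where $\widetilde\phi$ is the conjugate function. This is the outer function of modulus $e^{-\phi}$. It is a filter, and its mean is $\exp(-\int\phi)$; see \cite[Ch.~II]{garnett}. Hence
\[ \eps(\Phi_k)^2\leq2-2\exp\Big(-\int\phi\Big)\leq2\int\phi\leq2\sum_{j\geq k}(j-k+1)|E_j|,\]
which gives the stated bound.

The transform of $\Phi_kf$ has modulus $\min(|\widehat f|,2^k\lambda)$. For fixed $J\geq0$, its restriction to $\bigcup_{j\geq-J}E_j$ has $L^1$-norm $O(1)$, since that set has measure $O(1/\lambda)$. The square of the $L^2$-norm of the rest is at most $K\lambda\sum_{j<-J}2^{j+1}(|j|+1)$, and this sum tends to zero as $J\to\infty$. Thus $\Phi_kf$ is admissible.
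\end{proof}

\begin{lemma}[Filtering a progression]\label{filter-P}
Let $P$ be a sequence of progressions with difference $q$. For each fixed integer $k\geq0$ there is a sequence of filters $\Psi_{q,k}$ such that $\Psi_{q,k}1_P$ is admissible, $\lambda\eps(\Psi_{q,k})^2\leq2^{-k}$, and
\begin{equation}\label{holder}
\Vert\Delta_{jq}\Psi_{q,k}1_P\Vert_2^2\leq8j\qquad\text{for all }j\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Put $\rho:=1-2^{-k}/\lambda$ and $z:=e(q\theta)$, and define
\[ \Psi_{q,k}:=\frac{1+\rho}2\cdot\frac{1-z}{1-\rho z}.\]
This is a filter, because $4|1-\rho z|^2-(1+\rho)^2|1-z|^2=(1-\rho)^2|1+z|^2$. We have $|1-\Psi_{q,k}|\leq(1-\rho)/|1-\rho z|$, so $\eps(\Psi_{q,k})^2\leq1-\rho$.

The function $\Psi_{q,k}1_P$ is $\frac12(1+\rho)$ times a difference of two translates of $w:=\sum_{i\geq0}\rho^i1_{\{iq\}}$. Now $|\widehat w|\leq\min(2^k\lambda,1/2\Vert q\theta\Vert_\T)$. The restriction of $\widehat w$ to the set $\Vert q\theta\Vert_\T\leq R/\lambda$ has $L^1$-norm at most $2^{k+1}R$, and the square of the $L^2$-norm of the rest is at most $\lambda/2R$. So $w$ is admissible. Finally
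\[ \Vert\Delta_{jq}w\Vert_2^2\leq j+\frac{(1-\rho^j)^2}{1-\rho^2}\leq2j,\]
which gives \eqref{holder}.
\end{proof}

\section{Averaging over an approximate group}

In this section we construct the operators which will split $f$ into parts. They do the work of the averaging operators attached to Bourgain systems in \cite{green-sanders}. Since we have passed to a limit, they can be taken to be orthogonal projections.

\begin{definition}[The projections $\Pi_X$]
A \emph{large set} is a sequence $X$ of finite subsets of $\Z$ with $|X|\gg\lambda$. We write $\HH_X$ for the set of $u\in\HH$ such that $\{\tau_au:a\in X\}$ is totally bounded in $\HH$. This is a closed subspace, since translations are isometries, and $\Pi_X$ denotes the orthogonal projection onto it.
\end{definition}

\begin{lemma}[Basic properties]\label{basic}
Let $X$ be a large set.
\begin{enumerate}
\item $\Pi_X$ commutes with all filters, all translations and all the operators $Q_t$.
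\item If $u\in\HH_X$ and $\delta>0$, then $X$ may be partitioned into $O(1)$ parts so that $\Vert\tau_au-\tau_bu\Vert_2\leq\delta\sqrt\lambda$ whenever $a$ and $b$ lie in the same part.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) It is enough to show that each of these operators, and its adjoint, preserves $\HH_X$. For bounded Fourier multipliers this is clear, as they commute with translations. The operator $Q_t$ is self-adjoint, and $\tau_aQ_tu=Q_{t+a}\tau_au$. It therefore suffices to show that, for a single $v\in\HH$, the set of all $Q_sv$ is totally bounded. Any two sequences $s,s'$ are comparable, so
\[ \Vert Q_sv-Q_{s'}v\Vert_\HH^2=\big|\Vert Q_sv\Vert_\HH^2-\Vert Q_{s'}v\Vert_\HH^2\big|,\]
and the claim follows because $\Vert Q_sv\Vert_\HH^2\in[0,\Vert v\Vert_\HH^2]$.

(ii) Take a finite $\delta/4$-net $v_1,\dots,v_k$ for the orbit. For most $n$, every $a\in X$ satisfies $\Vert\tau_au-v_i\Vert_2\leq\delta\sqrt\lambda/2$ for some $i$, since otherwise a sequence of exceptions would be far from the net. Partition $X$ according to the least such $i$.
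\end{proof}

\begin{lemma}[Dichotomy]\label{dichotomy}
Let $X$ and $X'$ be large sets.
\begin{enumerate}
\item If $|X+X'|=O(\lambda)$ then $\Pi_X=\Pi_{X'}$.
\item If $\Pi_X\neq\Pi_{X'}$ then $\Pi_X\Pi_{X'}u=0$ for every flat $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Ruzsa's covering lemma \cite[Ch.~2]{tao-vu}, $X$ is covered by $O(1)$ translates of $X'-X'$. Since
\[ \Vert\tau_{a-a'}v-\tau_{b-b'}v\Vert_\HH\leq\Vert\tau_av-\tau_bv\Vert_\HH+\Vert\tau_{a'}v-\tau_{b'}v\Vert_\HH,\]
it follows that $\HH_{X'}\subseteq\HH_X$. The reverse inclusion holds by symmetry.

(ii) The projection $\Pi_X$ commutes with translations, so it preserves $\HH_{X'}$ and hence commutes with $\Pi_{X'}$. Thus $z:=\Pi_X\Pi_{X'}u$ lies in $\HH_X\cap\HH_{X'}$, and $\gamma:=\langle z,u\rangle_\HH=\Vert z\Vert_\HH^2$. Suppose that $\gamma>0$, and consider
\[ Z:=\{a\in\Z:|\langle\tau_az,u\rangle_{\ell^2}|\geq\gamma\lambda/2\}.\]
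We have $\sum_a|\langle\tau_az,u\rangle_{\ell^2}|^2\leq\Vert\widehat u\Vert_\infty^2\Vert z\Vert_2^2=O(\lambda^3)$, so $|Z|=O(\lambda)$.

Partition $X$ and $X'$ using Lemma \ref{basic}(ii), applied to $z$ with $\delta=\gamma/8\Vert u\Vert_\HH$. If $a,b$ lie in one part of $X$ and $a',b'$ lie in one part of $X'$, then $\Vert\tau_{a-b+a'-b'}z-z\Vert_2\leq2\delta\sqrt\lambda$, and so $a+a'\in b+b'+Z$. Therefore $|X+X'|=O(\lambda)$, and (i) gives $\Pi_X=\Pi_{X'}$.
\end{proof}

In particular, if $\Pi_1,\dots,\Pi_r$ are distinct projections of this type and $u$ is flat, then the vectors $\Pi_iu$ are orthogonal and
\begin{equation}\label{bessel}
\Big\Vert\sum_i\Pi_iu\Big\Vert_\HH^2=\sum_i\Vert\Pi_iu\Vert_\HH^2\leq\Vert u\Vert_\HH^2.
\end{equation}

\section{Concentration on generalised progressions}

We next show that suitable integer-valued functions split into integer-valued pieces, each lying in one of the spaces $\HH_X$. This is our counterpart of the concentration and refinement steps of \cite{green-sanders}. Decompositions of a set into structured pieces which do not interact also appear in work of Green and Sisask \cite{green-sisask}.

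A \emph{proper generalised progression} of rank $d$ is a set $\{x+\sum_{i=1}^dm_iq_i:0\leq m_i<l_i\}$ in which all the sums are distinct. We use the following combination of the Balog--Szemer\'edi--Gowers theorem and Freiman's theorem; see \cite[Chs.~2 and 5]{tao-vu}.

\begin{theorem}\label{bsgf}
For each $\delta>0$ there is $C(\delta)$ with the following property. If a finite non-empty set $E\subseteq\Z$ contains at least $\delta|E|^3$ solutions to $x_1+x_2=x_3+x_4$, then there is a proper generalised progression $W$, of rank at most $C(\delta)$ and size at most $C(\delta)|E|$, with $|E\cap W|\geq|E|/C(\delta)$.
\end{theorem}

By a \emph{box} we mean a sequence $W$ of proper generalised progressions with rank $O(1)$ and $\lambda\ll|W|\ll\lambda$. For any sequence $\theta$ we have
\begin{equation}\label{box}
e(\theta\,\cdot)1_W\in\HH_W.
\end{equation}
Indeed, for each $\delta>0$ we may divide $W$ into $O(1)$ parts, on each of which every coordinate $m_i$ varies by at most $\delta l_i$ and $e(\theta a)$ varies by at most $\delta$. If $a,b$ lie in the same part then $W+a$ and $W+b$ differ in at most $2d\delta|W|$ points.

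\begin{proposition}[Splitting]\label{split}
Let $t$ be a sequence of integers, and let $h$ be a sequence of integer-valued functions supported in $(-\infty,t]$, with $\Vert h\Vert_\infty=O(1)$ and $\Vert h\Vert_1=O(\lambda)$. Suppose that for each $\delta>0$ there is an admissible $u$ with $\Vert h-Q_tu\Vert_\HH\leq\delta$. Then for every $\eta>0$ we may write
\[ h=h_0+h_1+\dots+h_s,\]
where $s=O(1)$, the $h_j$ are restrictions of $h$ to disjoint sets, $\Vert h_0\Vert_\HH\leq\eta$, and each $h_j$ with $j\geq1$ lies in $\HH_{W_j}$ for some box $W_j$.
\end{proposition}

\begin{proof}
By the definition of admissibility, the hypothesis also holds with sequences $u\in\HH$ satisfying $\Vert u\Vert_A=O(1)$ in place of admissible ones.

We first claim that $h1_W\in\HH_W$ for every box $W$. Take such a $u$ with $\Vert h-Q_tu\Vert_\HH\leq\delta$. We approximate $u$ by random sampling, as in \cite{cls}. Choose $\theta_1,\dots,\theta_k$ independently with density $|\widehat u|/\Vert u\Vert_A$, and put
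\[ p(x):=\frac{\Vert u\Vert_A}k\sum_{j=1}^k\frac{\widehat u(\theta_j)}{|\widehat u(\theta_j)|}e(-x\theta_j).\]
For each $x$, the variable $p(x)$ has mean $u(x)$ and variance at most $\Vert u\Vert_A^2/k$. So for some choice of the $\theta_j$ we have $\Vert(u-p)1_W\Vert_2^2\leq\Vert u\Vert_A^2|W|/k$. If $k$ is a large enough constant, then $h1_W$ is within $2\delta$ of $Q_t(p1_W)$ in $\HH$. The latter lies in $\HH_W$ by \eqref{box} and Lemma \ref{basic}(i). As $\HH_W$ is closed, the claim follows.

Now fix $u\in\HH$ with $\Vert u\Vert_A=O(1)$ and $\Vert h-Q_tu\Vert_\HH\leq\eta/2$. Suppose that $E\subseteq\Supp h$ and that $w:=h1_E$ has $\Vert w\Vert_\HH>\eta$. Then
\[ |\langle w,u\rangle_\HH|=|\langle w,Q_tu\rangle_\HH|\geq\Vert w\Vert_\HH^2-\tfrac\eta2\Vert w\Vert_\HH\geq\eta^2/2.\]
By Parseval's identity and H\"older's inequality,
\[ \lambda\ll\Vert\widehat w\Vert_4\Vert\widehat u\Vert_{4/3}\leq\Vert\widehat w\Vert_4\Vert\widehat u\Vert_1^{1/2}\Vert\widehat u\Vert_2^{1/2}\ll\lambda^{1/4}\Vert\widehat w\Vert_4.\]
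Since $w$ is bounded, $E$ contains $\gg\lambda^3$ additive quadruples. Also $\lambda\ll|E|\ll\lambda$. Theorem \ref{bsgf} therefore provides a box $W$ with $|E\cap W|\geq c\lambda$, where $c>0$ depends on $h$, $u$ and $\eta$ but not on $E$.

Apply this repeatedly, taking $E$ to be the part of $\Supp h$ not yet covered. After $s=O(1)$ steps we have boxes $W_1,\dots,W_s$ such that the restriction $h_0$ of $h$ to the complement of their union has $\Vert h_0\Vert_\HH\leq\eta$. Put
\[ h_j:=h1_{W_j}\prod_{i<j}(1-1_{W_i}).\]
If $|W_i\cap W_j|=o(\lambda)$, then the $i$th factor may be dropped without changing $h_j$ as an element of $\HH$. Otherwise $Y:=W_i\cap W_j$ is a large set with $|W_i+Y|,|W_j+Y|=O(\lambda)$. Lemma \ref{dichotomy}(i) then gives $\HH_{W_i}=\HH_Y=\HH_{W_j}$, so that $1_{W_i}\in\HH_{W_j}$. The product of two uniformly bounded elements of $\HH_{W_j}$ clearly lies in $\HH_{W_j}$, and hence $h_j\in\HH_{W_j}$.
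\end{proof}

\section{Functions with many almost-periods}\label{sec-periods}

In a finite group, an integer-valued function with many periods is a combination of cosets. The next lemma is the substitute for this fact in $\Z$. It concerns a single function rather than a sequence.

\begin{lemma}\label{periods}
For each $c\in(0,1]$ there is an integer $L_0(c)$ with the following property. Let $\lambda\geq2/c$, and let $g:\Z\to\Z$ have finite support contained in $(-\infty,t]$. Suppose that $B$ is a finite set of at least $c\lambda$ positive integers, and that $\Vert Q_t\Delta_ag\Vert_1\leq\lambda$ for all $a\in B$. Then $\cx(g)\leq L_0(c)$.
\end{lemma}

\begin{proof}
For $a\geq0$ write $\omega(a):=\Vert Q_t\Delta_ag\Vert_1$. The identity $\Delta_{a+a'}=\Delta_a+\tau_a\Delta_{a'}$ shows that $|\omega(a+a')-\omega(a)|\leq\omega(a')$ for $a,a'\geq0$. Hence $\omega(y)\leq m\lambda$ whenever $y\geq0$ is a signed sum of at most $m$ elements of $B$.

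Let $T:=\max B$ and $q:=\gcd B$. For $x\leq t$ we have $g(x)=\sum_{j\geq0}\Delta_Tg(x-jT)$. It follows that any $T$ consecutive integers contain at most $\omega(T)\leq\lambda$ points of $\Supp g$.

Let $D$ be the image of $B\cup-B$ in $\Z/T\Z$. It contains $0$, has at least $c\lambda$ elements and generates $q\Z/T\Z$. Put $k:=\lceil2/c\rceil$, and let $Y$ be the set of $y\in[0,T)$ whose image lies in the sumset $(3k+1)D$. Every $y\in Y$ is a signed sum of at most $m:=6k+3$ elements of $B$, so $\omega(y)\leq m\lambda$. If $(3k+1)D$ is not all of $q\Z/T\Z$, then there are elements whose word lengths with respect to $D$ are exactly $0,3,\dots,3k$. The translates of $D$ by these elements are disjoint subsets of $(3k+1)D$. Thus either $|Y|\geq2\lambda$ or $Y=q\Z\cap[0,T)$.

Suppose that $|Y|\geq2\lambda$. For each $x\in\Supp g$, at least half of the $y\in Y$ have $g(x-y)=0$. Therefore $\frac12|Y|\Vert g\Vert_1\leq\sum_{y\in Y}\omega(y)$, and so $\Vert g\Vert_1\leq2m\lambda$.

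Suppose instead that $Y=q\Z\cap[0,T)$. Since $T/q\geq|B|\geq2$, the integer $b:=\lfloor T/2q\rfloor$ is at least $c\lambda/3$. Divide the part of each residue class modulo $q$ lying in $(-\infty,t]$ into blocks of $b$ consecutive terms. For a block $I$ let $I':=I-bq$ be the preceding one. Then
\[ \sum_I\sum_{x'\in I'}\sum_{x\in I}|g(x)-g(x')|\leq\sum_{j=1}^{2b-1}\omega(jq)\leq2bm\lambda.\]
For each $I$ choose $x'\in I'$ to minimise the innermost sum, and let $g'$ take the constant value $g(x')$ on $I$. Put $g'=0$ to the right of $t$. Then $\Vert g-g'\Vert_1\leq2m\lambda$, and
\[ b\sum_I|g'(I)-g'(I')|=\Vert Q_t\Delta_{bq}g'\Vert_1\leq\omega(bq)+2\Vert g-g'\Vert_1\leq5m\lambda.\]
So $g'$ is a sum of at most $15m/c$ functions $\pm1_P$, where each $P$ runs from the start of a block to the last term of its residue class in $(-\infty,t]$.

In both cases we may take $L_0(c)=\lceil15m/c\rceil$.
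\end{proof}

\section{The inductive step}\label{sec-step}

We can now prove Lemma \ref{step}. Recall that $f$ is a sequence of $(K,\lambda)$-tame functions with $\lambda\to\infty$. We must choose $L_*$ first, and then show that $\cx(Q_tf)=O(1)$ implies $\cx(Q_tf)\leq L_*$.

\begin{proof}[Proof of Lemma \ref{step}]
\emph{Choice of $L_*$.} Let $\Phi:=\Phi_0$ be the filter of Lemma \ref{filter-f}, and put $u:=\Phi f$, which is flat. Choose a constant $M\geq1$ with $\eps(\Phi)\sqrt\lambda\leq M$, and set $\eta:=1/20(M+1)$. By \eqref{bessel} there are distinct projections $\Pi_1,\dots,\Pi_r$, each of the form $\Pi_X$, such that
\begin{equation}\label{tail}
\sum_{\Pi\notin\{\Pi_1,\dots,\Pi_r\}}\Vert\Pi u\Vert_\HH^2\leq\eta^2.
\end{equation}
Here $\Pi$ runs over the distinct projections attached to large sets.

Apply Lemma \ref{basic}(ii) to $\Pi_iu$, take the largest part, and subtract its least element from its other elements. This gives a constant $c_i\in(0,1]$ and a set $B_i$ of at least $c_i\lambda$ positive integers such that
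\begin{equation}\label{Bi}
\Vert\Delta_a\Pi_iu\Vert_\HH\leq\eta\qquad\text{for all }a\in B_i.
\end{equation}
We define $L_*:=2+\sum_{i=1}^rL_0(c_i)$.

\emph{Splitting an initial segment.} Suppose that $\cx(Q_tf)=O(1)$, and write
\[ Q_tf=S+h,\qquad S=\sum_{j=1}^l\pm1_{P_j},\qquad l=O(1),\qquad\Vert h\Vert_1=O(\lambda).\]
Applying $Q_t$, we may assume that $h$ and the $1_{P_j}$ are supported in $(-\infty,t]$. Note that $h$ is integer-valued and bounded. Let $q_j$ be the difference of $P_j$, and put $\Psi_k:=\prod_j\Psi_{q_j,k}$.

By Lemmas \ref{filter-f} and \ref{filter-P}, the sequence $u_k:=\Phi_k\Psi_k(f-S)$ is admissible. By \eqref{causal} we have $Q_tu_k=Q_t\Phi_k\Psi_kh$, and so \eqref{near-id} gives
\[ \Vert h-Q_tu_k\Vert_2\leq\Vert h\Vert_1\eps(\Phi_k\Psi_k)\ll(k+1)^{1/2}2^{-k/2}\sqrt\lambda,\]
with an implied constant independent of $k$. Proposition \ref{split} therefore applies, and yields $h=h_0+h_1+\dots+h_s$ with $\Vert h_0\Vert_\HH\leq\eta$.

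Fix $k$ so large that $\Psi:=\Psi_k$ has $\eps(\Psi)\sqrt\lambda\leq1$. Call the functions $\pm1_{P_j}$ and $h_1,\dots,h_s$ the \emph{pieces}. For each piece $g$, the sequence $\Psi g$ is flat and lies in some $\HH_X$. For $g=h_j$ this is clear, as $\Vert\widehat h_j\Vert_\infty\leq\Vert h\Vert_1$. For $g=\pm1_{P_j}$ it follows from Lemma \ref{filter-P}, with $X=\{q_j,2q_j,\dots,\lceil\lambda\rceil q_j\}$. Attach the projection $\Pi_X$ to $g$. By Lemma \ref{dichotomy}(ii), every other projection annihilates $\Psi g$.

For $1\leq i\leq r$ let $f_i$ be the sum of the pieces attached to $\Pi_i$. Let $f_0$ be the sum of the remaining pieces, and let $\Pi_0$ be the sum of the distinct projections attached to them. The $f_i$ are bounded and integer-valued, and
\begin{equation}\label{decomp}
Q_tf=f_0+f_1+\dots+f_r+h_0.
\end{equation}
For $0\leq i\leq r$ we have $\Pi_i\Psi(f_0+\dots+f_r)=\Psi f_i$. By \eqref{bessel} we have $\Vert\Pi_ih_0\Vert_\HH\leq\eta$, since $h_0$ is flat. By \eqref{bessel} and \eqref{tail} we also have $\Vert\Pi_0u\Vert_\HH\leq\eta$.

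\emph{Almost-invariance of the parts.} From \eqref{causal} and \eqref{decomp},
\[ Q_t\Psi u=Q_t\Phi\Psi(f_0+\dots+f_r)+Q_t\Phi\Psi h_0,\]
and each of the three terms lies in $\HH$. Applying $\Pi_i$ and using Lemma \ref{basic}(i), we obtain
\begin{equation}\label{key}
Q_t\Phi\Psi f_i=Q_t\Psi\Pi_iu-Q_t\Phi\Psi\Pi_ih_0\qquad(0\leq i\leq r).
\end{equation}
Taking $i=0$ gives $\Vert Q_t\Phi\Psi f_0\Vert_\HH\leq2\eta$. If $i\geq1$ and $a\in B_i$, then $Q_t\Delta_aQ_t=Q_t\Delta_a$ because $a>0$. Applying $Q_t\Delta_a$ to \eqref{key} and using \eqref{Bi}, we find that
\[ \Vert Q_t\Phi\Psi\Delta_af_i\Vert_\HH\leq3\eta.\]
This holds for every sequence $a\in B_i$, and in particular for the worst choice of $a$ at each $n$.

It follows that, for most $n$, we have $\Vert Q_t\Phi\Psi v\Vert_2\leq\beta:=4\eta\sqrt\lambda$ simultaneously for $v=f_0$ and for all $v=\Delta_af_i$ with $1\leq i\leq r$ and $a\in B_i$. These functions are integer-valued with $\Vert v\Vert_\infty=O(1)$, and $\beta\eps(\Phi\Psi)\leq4\eta(M+1)=\frac15$. Lemma \ref{rigid} now shows that
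\[ \Vert Q_tv\Vert_1\leq\Vert Q_tv\Vert_2^2\leq64\eta^2\lambda\leq\lambda.\]
Hence $\cx(f_0)\leq1$, and $\cx(f_i)\leq L_0(c_i)$ for $i\geq1$ by Lemma \ref{periods}. Finally $\Vert h_0\Vert_1\leq\Vert h_0\Vert_2^2\leq\lambda$, so $\cx(h_0)\leq1$. From \eqref{decomp} we conclude that $\cx(Q_tf)\leq L_*$.
\end{proof}

\section{Sums of progressions}\label{sec-sums}

To prove Theorem \ref{sharp} we need a sharp lower bound for a signed sum of boundedly many progressions. We begin by sorting the progressions according to their differences. Write
\[ d(q,q'):=\max(q,q')/\gcd(q,q').\]
This is the height of the fraction $q/q'$, so $d(q,q'')\leq d(q,q')d(q',q'')$.

\begin{lemma}[Normal form]\label{normal}
Let $S$ be a sequence of sums of $O(1)$ functions $\pm1_P$. Then $S=S_1+\dots+S_r$ with $r=O(1)$, where each $S_k$ is a sum of $O(1)$ functions $\pm1_P$ with a common difference $q_k$, and $d(q_k,q_l)\to\infty$ for $k\neq l$.

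If $N\to\infty$, we may instead arrange that each $S_k$ has $N^{o(1)}$ terms and that $d(q_k,q_l)\geq N^c$ for $k\neq l$, with $c>0$ a constant.
\end{lemma}

\begin{proof}
Call two of the given differences $q,q'$ equivalent if $d(q,q')=O(1)$. The least common multiple $q_k$ of an equivalence class is $O(1)$ times each of its members. We may therefore split each progression in the class into $O(1)$ progressions of difference $q_k$, and the first statement follows. For the second, replace $O(1)$ by $N^{o(1)}$ in this argument.
\end{proof}

The constant $\kappa=4/\pi^2$ enters through the following estimate.

\begin{lemma}[Step functions]\label{stepfn}
Let $\lambda\geq2$. Suppose that $\psi:\Z\to\Z$ has support of finite size $L\geq1$ and that $\Vert\Delta_1\psi\Vert_1\leq m$. Then
\[ \int_{|\theta|\leq1/\lambda}|\widehat\psi(\theta)|\,d\theta\geq\kappa\log(L/\lambda)-O_m(1).\]
\end{lemma}

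\begin{proof}
We may assume that $L>m\lambda$. Write $J:=(\Delta_1\psi)^\wedge=\sum_jc_je(x_j\theta)$, where $x_1<x_2<\cdots$ and the $c_j$ are non-zero integers with $\sum c_j=0$ and $\sum|c_j|\leq m$. For $\theta>0$ we have $|\widehat\psi(\pm\theta)|\geq|J(\theta)|/2\pi\theta$. Cut the interval $[m/L,1/\lambda]$ at the reciprocals of the gaps $x_{j+1}-x_j$. It suffices to show that each of the resulting intervals $[\alpha,\beta]$, of which there are at most $m$, satisfies
\begin{equation}\label{band}
\int_\alpha^\beta|J(\theta)|\frac{d\theta}\theta\geq\frac4\pi\log\frac\beta\alpha-O_m(1).
\end{equation}

Every gap is either at most $1/\beta$, in which case we call it short, or at least $1/\alpha$. Group the $x_j$ into clusters joined by short gaps, and move each $x_j$ to the least point of its cluster. This changes $J(\theta)$ by $O_m(\theta/\beta)$, and hence changes the integral in \eqref{band} by $O_m(1)$. The new polynomial $J'$ is not zero. For otherwise $\psi$ would be supported on the short gaps, giving $L\leq(m-1)/\beta<L$. Its coefficients sum to zero, so
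\[ J'(\theta)=\sum_{k=0}^rb_ke(y_k\theta),\]
where $r\geq1$, the $b_k$ are non-zero integers, and $y_{k+1}-y_k\geq1/\alpha$.

Put $D:=y_r-y_0$, $p(\theta):=b_0e(y_0\theta)+b_re(y_r\theta)$ and $\sigma:=\overline p/|p|$. The function $|p|$ has period $1/D\leq\alpha$. Its mean is non-decreasing in $|b_0|$ and in $|b_r|$, by convexity, and so is at least $\int_0^1|1+e(\theta)|\,d\theta=4/\pi$. For $0<k<r$, replacing $\theta$ by $\theta+1/D$ multiplies $e(y_k\theta)\sigma(\theta)$ by $e((y_k-y_0)/D)$, and $\Vert(y_k-y_0)/D\Vert_\T\geq1/\alpha D$. Summing a geometric series, we see that the integral of $e(y_k\theta)\sigma(\theta)$ over any interval is $O(\alpha)$. Thus for every $\xi\geq\alpha$,
\[ \int_\alpha^\xi|J'|\geq\operatorname{Re}\int_\alpha^\xi J'\sigma\geq\frac4\pi(\xi-\alpha)-O_m(\alpha).\]
Integration by parts gives \eqref{band}.
\end{proof}

\begin{proposition}\label{sums}
Suppose that $\lambda\to\infty$, and that $S$ is a sequence of sums of $O(1)$ functions $\pm1_P$ with $|\Supp S|\gg N$. Then there is a set $\Omega\subseteq\T$ of measure $O(1/\lambda)$ such that
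\[ \int_\Omega|\widehat S|\geq\kappa\log(N/\lambda)-O(1).\]
\end{proposition}

\begin{proof}
Write $S=S_1+\dots+S_r$ as in the first part of Lemma \ref{normal}. Put $L_k:=|\Supp S_k|$ and $\Lambda_k:=\log^+(L_k/\lambda)$. We may assume that $L_1\gg N$. Define
\[ \Omega_k:=\{\theta:\Vert q_k\theta\Vert_\T\leq1/\lambda\},\qquad\Omega:=\bigcup_k\Omega_k,\qquad a_k:=\widehat S_k1_{\Omega_k}.\]
Since $|\widehat S_k(\theta)|\ll\min(L_k,1/\Vert q_k\theta\Vert_\T)$, we have $|\widehat S-\sum_ka_k|=O(\lambda)$ everywhere.

Some residue class $x+q_k\Z$ contains $\gg L_k$ points of $\Supp S_k$. Put $\psi(j):=S_k(x+q_kj)$. Then
\[ e(x\theta)\widehat\psi(q_k\theta)=\frac1{q_k}\sum_{j=0}^{q_k-1}e(-xj/q_k)\widehat S_k(\theta+j/q_k).\]
As $\Omega_k$ is invariant under translation by $1/q_k$, Lemma \ref{stepfn} gives
\begin{equation}\label{diag}
\int|a_k|\geq\int_{|\theta|\leq1/\lambda}|\widehat\psi|\geq\kappa\Lambda_k-O(1).
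\end{equation}
(If $L_k\leq\lambda$ the bound is trivial.)

Now let $k\neq l$ and $d:=d(q_k,q_l)$. We claim that for $s\geq2$,
\[ \big|\{\theta:\Vert q_k\theta\Vert_\T<1/s,\ \Vert q_l\theta\Vert_\T<1/s\}\big|\leq\frac4{s^2}+\frac2{sd}.\]
To see this we may assume that $q_k$ and $q_l$ are coprime and that $q_k=d$. Write $\theta=(j+y)/d$ with $j\in\Z/d\Z$ and $|y|<1/s$. For fixed $y$ the $d$ points $q_l\theta$ are equally spaced, so at most $2d/s+1$ of them lie within $1/s$ of zero. This proves the claim. Integrating it over $\lambda<s<\min(L_k,L_l)$, and using $|\Omega_k|=2/\lambda$ for smaller $s$, we obtain
\begin{equation}\label{offdiag}
\int\min(|a_k|,|a_l|)\ll1+d^{-1}\min(\Lambda_k,\Lambda_l).
\end{equation}

Pointwise, $|\sum_ka_k|\geq\sum_k|a_k|-2\sum_{k<l}\min(|a_k|,|a_l|)$. Since $d\to\infty$, the estimates \eqref{diag} and \eqref{offdiag} therefore give
\[ \int_\Omega|\widehat S|\geq\kappa\Lambda_1+(\kappa-o(1))\sum_{l\geq2}\Lambda_l-O(1)\geq\kappa\log(N/\lambda)-O(1).\qedhere\]
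\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that there is a sequence of sets $A$ for which
\[ D:=\kappa\log N-\Vert1_A\Vert_A\to\infty.\]
We shall find a level at which $1_A$ is tame and above which half of this deficit remains. Let $\mu$ be the measure of Section \ref{sec-main}, and put $F(y):=\mu([0,y])$. The function $F(y)-y$ is upper semicontinuous, and so attains its maximum over $[0,\infty)$ at some point $y_0$. Then
\[ F(y_0)\geq y_0,\qquad F(y_0+s)\leq F(y_0)+s\quad(s\geq0).\]
Put $H:=F(y_0)+D$. The restriction of $\mu$ to $[0,y_0+3H/2]$ has mass at most $5H/2$. Applying \eqref{maximal} to it, we find $y\in[y_0+H/2,y_0+H]$ such that $\mu([y-s,y+s])\leq40s$ for $s\leq H/2$. For larger $s$ we have $\mu([y-s,y+s])\leq2H+s\leq5s$. By \eqref{tame-crit}, $1_A$ is $(42,\lambda)$-tame with $\lambda:=e^y$, and $\lambda\geq e^{D/2}\to\infty$.

Since $\kappa<\frac12$, we have $\kappa y\leq\kappa(2F(y_0)+D)\leq F(y)+D/2$. Hence
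\begin{equation}\label{deficit}
\int_{|\widehat1_A|>\lambda}|\widehat1_A|\leq\Vert1_A\Vert_A-F(y)\leq\kappa\log(N/\lambda)-D/2.
\end{equation}
In particular $\lambda=o(N)$.

By Theorem \ref{main}, $1_A=S+h$, where $S$ is a sum of $O(1)$ functions $\pm1_P$ and $\Vert h\Vert_1=O(\lambda)$. Thus $|\Supp S|\geq N/2$, and Proposition \ref{sums} provides a set $\Omega$. Since $|\Omega|=O(1/\lambda)$ and $|\widehat h|=O(\lambda)$,
\[ \int_{|\widehat1_A|>\lambda}|\widehat1_A|\geq\int_\Omega|\widehat1_A|-O(1)\geq\int_\Omega|\widehat S|-O(1)\geq\kappa\log(N/\lambda)-O(1).\]
This contradicts \eqref{deficit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For either part, take a sequence of counterexamples to the existence of the constants, with $K$ (and $\eps$) fixed. Necessarily $N\to\infty$. By Theorem \ref{inverse}, $1_A$ agrees outside $N^{1/2}$ points with a sum $S$ of $O(1)$ functions $\pm1_P$.

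Apply Lemma \ref{normal}, using the first statement for (i) and the second for (ii). The support of each $S_k$ is a disjoint union of progressions of difference $q_k$, which we call \emph{runs}. There are $O(1)$ runs in the first case and $N^{o(1)}$ in the second. The function $S$ is non-zero at every point which lies in exactly one run. Let $P$ be a longest run. A run of $S_k$ and a run of $S_l$, where $k\neq l$, have at most $1+|P|/d(q_k,q_l)$ points in common.

(i) Here $|P|\gg N$, and $S\neq0$ on all but $o(|P|)$ points of $P$. Thus $|P|=O(N)$, and only $o(N)$ points lie in more than one run. The union of the runs therefore differs from $A$ in $o(N)$ points, a contradiction.

(ii) Here $|P|\geq N^{1-o(1)}$, and
\[ |P\setminus A|\leq N^{1/2}+N^{o(1)}(1+|P|N^{-c})\leq|P|N^{-c'}\]
for some constant $c'\in(0,\frac12)$. So $A$ contains $\gg N^{c'}$ consecutive terms of $P$, again a contradiction.
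\end{proof}

\section{Possible improvements}

Because we argue with ultrafilters, we obtain no value for the constant $C$ in Theorem \ref{sharp} and no explicit bound on $L$ in Theorem \ref{inverse}. In this respect the results of \cite{bloom-green}, which are polynomial in $K$, are not superseded. It would be interesting to replace the projections $\Pi_X$ by averages over explicit Bourgain systems, as in \cite{green-sanders}, and so obtain effective bounds.

Some error term is needed in Theorem \ref{inverse}, since adjoining an arbitrary set of $(\log N)^2$ points to $A$ changes $\Vert1_A\Vert_A$ by at most $\log N$.

The proof of Theorem \ref{sharp} applies without change to any $f:\Z\to\Z$ with $N$ points in its support, with $C$ then depending on $\Vert f\Vert_\infty$. However, it uses integrality throughout. It says nothing about the best constant for complex coefficients of modulus at least one, which are allowed in \cite{mps}.

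Finally, the exact form of the strong Littlewood conjecture remains open. Modifying a progression at boundedly many points alters its norm by $O(1)$, and our method cannot determine the sign of such a change.

\end{document}
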